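\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\p}{\partial}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\osc}{\operatorname{osc}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Homogenization of the stochastic mean curvature flow]{Homogenization and Gaussian fluctuations of the stochastic mean curvature flow of graphs at fixed noise intensity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper determines the large-scale behavior of the mean curvature flow of $d$-dimensional graphs, $d\ge2$, driven by an additive noise which is white in time and has finite range in space. The noise intensity is small but fixed. As the correlation length tends to zero, the solution converges to that of a deterministic quasilinear equation with an effective diffusion matrix. A plane roughens at most polylogarithmically, and for surfaces in $\mathbb R^3$ its fluctuations converge to the Edwards--Wilkinson equation. The proof is an induction on scales which uses neither a divergence structure nor an invariant measure. Its main tool is a holomorphic extension of the solution map to complex initial data.
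\end{abstract}

\maketitle

\section{Introduction}\label{sec-1}

Under the mean curvature flow (MCF), a hypersurface of $\mathbb R^{d+1}$ moves with normal velocity equal to its mean curvature. For the graph of a function $u$ this law reads
\[
u_t=a(\nabla u):D^2u,\qquad a(q):=I-\frac{q\otimes q}{1+q\cdot q}.
\]
For physical interfaces it is a macroscopic law. On small scales an interface is noisy, and one expects a deterministic curvature flow, with coefficients modified by the noise, to emerge on large scales (cf.~\cite{Sp}).

The theory of the stochastic MCF of graphs has mostly concerned noises with a fixed correlation length. Curves were treated by Es-Sarhir and von Renesse \cite{ER} and by Dareiotis and Gess \cite{DG}. For $d\ge2$, martingale solutions were constructed in \cite{HRR,DHR} for spatially constant noise, and by Wu and Zhang \cite{WZ} for a regularized thermal noise. Feng, Li and Prohl \cite{FLP} analyzed finite element methods for $d=1$. They also asked which noise intensities are admissible and what happens as the noise loses its spatial correlation, and they studied these questions numerically.

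We consider the stochastic partial differential equation (SPDE)
\begin{equation}\label{e1.1}
du=a(\nabla u):D^2u\,dt+\epsilon\,dW,\qquad W=\psi*\mathcal B,
\end{equation}
on the torus $\T_N=\mathbb R^d/N\mathbb Z^d$. Here $\mathcal B$ is a cylindrical Wiener process on $L^2(\T_N)$, and $\psi\in C_c^\infty(B_{1/2})$ is nonnegative with $\|\psi\|_{L^2}=1$. Geometrically, \eqref{e1.1} is the MCF in a random vertical velocity field. For $d=1$ it is the additive-noise flow of \cite[Section 4]{ER}. The rescaled function $u^N(x,t)=N^{-1}u(Nx,N^2t)$ solves
\begin{equation}\label{e1.2}
du^N=a(\nabla u^N):D^2u^N\,dt+\epsilon\,dW^N\qquad\text{on }\T_1,
\end{equation}
where $W^N(x,t)$ has variance $t$ and correlation length $1/N$. This scaling is critical: the noise produces slopes of order $\epsilon$, however large $N$ is.

Our goal is to pass to the limit $N\to\infty$ with $\epsilon$ \emph{fixed}. For every $d\ge2$, slopes in a given bounded range, and small $\epsilon$, we prove the following.
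\begin{itemize}
\item The solution $u^N$ converges uniformly, in probability, to the solution of a deterministic equation $\bar u_t=\bar a(\nabla\bar u):D^2\bar u$ (Theorem \ref{thm4.2}).
\item A plane evolving by \eqref{e1.1} stays within distance $(\log N)^C$ of its initial position up to time $N^2$ (Theorem \ref{thm4.1}).
\item For $d=2$, its deviation from that position converges to the solution of the Edwards--Wilkinson equation with diffusion matrix $\bar a$ (Theorem \ref{thm4.3}).
\end{itemize}

Limits of this kind are known for uniformly convex gradient dynamics and related equations in divergence form \cite{FS,GOS,AD,CDS}. Equation \eqref{e1.1} is degenerate, it is not in divergence form when $d\ge2$, and no invariant measure is known explicitly. The homogenization results \cite{AC,FI} for the forced MCF concern ballistic motion and first-order limits. For KPZ equations, Gaussian limits have been obtained at fixed coupling in $d\ge3$ \cite{MU,DGRZ}, and in $d=2$ with a coupling that tends to zero \cite{CSZ,CET}. To our knowledge, no limit of \eqref{e1.2} at fixed $\epsilon$ was known for any $d\ge2$.

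The main difficulty is that the linearization of \eqref{e1.2} contains a drift of order $N$, which depends on the solution. One has to show that this drift averages out for every solution near a plane, and for perturbations of every amplitude. A symmetry and concentration give the cancellation, but only for perturbations larger than the fluctuations. We transfer it to infinitesimal perturbations by extending the solution map holomorphically and applying the two-constants theorem (Proposition \ref{prop3.1}). Regions of atypical noise, in which this extension is lost, are then crossed with the maximum principle.

Several ingredients are borrowed. Induction on scales with tolerance for rare bad regions goes back to work on diffusions in random environments \cite{BK,SZ}. Large-scale regularity by harmonic approximation comes from \cite{AL,GNO}, and its use for linearized equations from \cite{AFK}. Variances of monotone growth models were bounded through the linearized flow in \cite{Ch}. The final passage to the limit follows \cite{BS}.

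The paper is organized as follows. Section \ref{sec-2} contains the deterministic estimates. Section \ref{sec-3} carries out the induction on scales. Section \ref{sec-4} states and proves the limit theorems.

\section{Preliminaries and gradient estimates}\label{sec-2}

Throughout, $d\ge2$, $0\le\epsilon\le1$, and the noise is two-sided in time. Distances in space-time are parabolic, that is, $\max(|x-x'|,|t-t'|^{1/2})$. On a closed cylinder $Q$ with initial time $t_0$, put $g=\epsilon(W-W(t_0))$. A \emph{solution} in $Q$ is a function $u=v+g$, with $v$ smooth in $x$ and $C^1$ in $t$, such that
\[
v_t=a(\nabla v+\nabla g):(D^2v+D^2g).
\]
A solution on a torus is one with periodic gradient. We write $\|g\|$ for the sum of the sup norms and the $\frac14$-H\"older seminorms in time of $D^kg$, $k\le3$. We write $\langle u\rangle$ for the parabolic $C^{1/2}$ norm of $(\nabla u,D^2u)$. The linearized operator is
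\begin{equation}\label{e2.1}
\cL_uw=w_t-a(\nabla u):D^2w-b\cdot\nabla w,\qquad b=-\frac{2\,a(\nabla u)D^2u\,\nabla u}{1+|\nabla u|^2}.
\end{equation}
The difference of two solutions solves a linear equation of the same type, so the comparison principle holds. By a linear change of variables and scaling, Schauder constants depend polynomially on the ellipticity ratio and on the H\"older norms of the coefficients.

\begin{lemma}\label{lem2.1}
Let $u$ be a solution in a cylinder $Q$ of height $T$, and let $\|g\|\le H$ with $H\ge2$.
\begin{enumerate}
\item[(a)] $\sup_Q|\nabla u|$ exceeds the supremum of $|\nabla u|$ on the parabolic boundary by at most $CH(1+T)$. The same holds on a torus.
\item[(b)] If $Q$ is a unit cylinder, then $|\nabla u|$ is bounded on the half cylinder in terms of $H$ and $\osc_Qu$.
\item[(c)] If $Q$ is a unit cylinder and $|\nabla u|\le H$, then $\langle u\rangle\le H^C$ on the half cylinder.
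\end{enumerate}
\end{lemma}

\begin{proof}
Put $\mathcal A=\p_t-a(\nabla u):D^2$, $|\xi|_a^2=a(\nabla u)\xi\cdot\xi$ and $\gamma=|\nabla v|$. Let $E=a_{ij}v_{ik}v_{jk}\ge|\nabla\gamma|_a^2$ and $X=D^2u\nabla v=\gamma\nabla\gamma+D^2g\nabla v$. Differentiating the equation gives
\[
\mathcal A\frac{\gamma^2}2=-E-\frac{2\,aX\cdot(X+D^2u\nabla g)}{1+|\nabla u|^2}+O(H\gamma).
\]
We have $|D^2u\nabla g|_a^2\le CH^2(E+H^2)$. Where $\gamma\ge CH$, Young's inequality therefore bounds the right side by $-\frac52|\nabla\gamma|_a^2+CH\gamma$. In that region
\begin{equation}\label{e2.2}
\mathcal A\gamma\le CH,\qquad \mathcal A\gamma^{-1/2}\ge-C\gamma^{-1/2}.
\end{equation}
The first inequality gives (a).

For (b) we use Korevaar's argument \cite{Ko}. Let $\phi=\mu(v-\sup v)+\chi$, where $\mu=(2+2\osc v)^{-1}$ and the cutoff $\chi$ equals $1$ on the half cylinder and $0$ on the parabolic boundary. Then $\mathcal A\phi$ is bounded, and $|\nabla\phi|_a^2\ge\mu^2/2$ where $\gamma$ is large. For large $K$, the function $\eta=e^{K\phi}-1$ thus satisfies $\mathcal A\eta<-C\eta$ there. By \eqref{e2.2}, a positive maximum of $\eta\gamma^{1/2}$ can only occur where $\gamma$ is bounded.

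For (c), let $2R$ be the maximum of $|D^2u|$ times the distance to the parabolic boundary. Suppose that $R$ exceeds a large power of $H$. Rescale around the maximum point so that $|D^2u(0)|=1$, and normalize $g(0)=0$. Then $|D^2u|\le2$ on the cylinder of radius $R$, and Schauder estimates give $\langle v\rangle\le H^C$ in its interior. For $-S\le t\le0$, with $S=R^{1/10}$, the function $v$ solves the MCF up to an error $CHR^{-1/2}S^{1/4}$.

Let $\bar v$ be the MCF starting from a periodic Lipschitz extension of $v(-S)$. The Ecker--Huisken estimate \cite[Section 3]{EH} bounds the squared curvature by $C/t$ times the fourth power of the gradient function. Hence $|D^2\bar v(\cdot,0)|\le H^CS^{-1/2}$. The difference $v-\bar v$ solves a linear equation with bounded coefficients, and comparison with $e^{Ct}\cosh|x|$ gives $|v-\bar v|\le CHR^{-1/4}$ on $B_1\times\{0\}$. Second differences with step $R^{-1/10}$ now yield $1\le H^CR^{-1/20}$. Thus $R\le H^C$, and Schauder estimates finish the proof.
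\end{proof}

By (a) and the classical theory of quasilinear equations \cite[Chapter VI]{LSU}, the initial value problem on a torus has a unique global solution. It depends smoothly on the data and on the noise path. Lipschitz data are handled by uniform approximation.

\begin{lemma}\label{lem2.2}
Let $u^0,u^1$ be solutions in $Q$ and let $\eta>0$. They are joined by a $C^1$ family $(u^s)_{0\le s\le1}$ of solutions in $Q$ with
\[
\inf_Q(u^1-u^0)-\eta\le\p_su^s\le\sup_Q(u^1-u^0)+\eta .
\]
\end{lemma}

\begin{proof}
Extend $g$ and $v^i=u^i-g$ to a large torus, enlarging the range of $v^1-v^0$ by at most $\eta/3$ at each end. The extensions solve the equation up to residuals $f^i$ which vanish on $Q$. Let $\chi(x)\ge0$ be smooth and vanish exactly on the base of $Q$. Add
\[
-K\chi\bigl(v-(1-s)v^0-sv^1\bigr)+(1-s)f^0+sf^1
\]
to the right side of the equation, and solve with initial value $(1-s)v^0+sv^1$. The proof of \eqref{e2.2} still gives a gradient bound, so the solution $v^s$ is global. Given $\eta'>0$, we have $|f^1-f^0|\le\eta'(1+K\chi)$ for large $K$. The maximum principle for $\p_sv^s$ gives the claim.
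\end{proof}

We shall also use the two-constants theorem. Let $F$ be holomorphic on the ball of radius $\sigma$ in a complexified Banach space. Suppose that $\|F\|\le M$ there, and that $\|F\|\le\eta M$ at real points, where $\eta\le1$. Then
\begin{equation}\label{e2.3}
\|F(f)\|\le M\eta^{1-C\theta}\qquad\text{for }\|f\|\le\theta\sigma,\quad\theta\le\tfrac14.
\end{equation}
Indeed, $\log\|F(\operatorname{Re}f+z\operatorname{Im}f)\|$ is subharmonic in the upper half disc of radius $1/(2\theta)$, whose arc has harmonic measure at most $C\theta$ at $z=i$.

\section{Multiscale analysis}\label{sec-3}

Fix $p_*>0$ and a slope $|p|\le p_*$, and write $\hat u=u-p\cdot x$. Constants depend only on $d$, $\psi$ and $p_*$. Set
\[
\beta=\tfrac1{10},\qquad\alpha=10^{-7},\qquad\kappa=4\cdot10^{-4}.
\]
A \emph{scale} is a power of $2$. To each scale $r$ we shall attach a symmetric matrix $A_r=A_r(p)$. We denote by $P^A_t$ the semigroup generated by $A:D^2$.

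The \emph{planar solution} $U$ on a torus is the solution starting from $p\cdot x$. The map $u(x,t)\mapsto-u(-x,t)$ preserves the equation and the law of the noise. Hence a solution with deterministic odd initial value has mean zero at $x=0$. By translation invariance,
\begin{equation}\label{e3.1}
\E\,\hat U(x,t)=0\qquad\text{for all }x,t.
\end{equation}

\subsection{The induction hypothesis}\label{sec-3.1}

For $z=(x,t)$, the \emph{box} of scale $r$ with vertex $z$ is $Q_r(z)=\bar B_{r\log r}(x)\times[t-r^2,t]$. A solution is \emph{flat} in it if $\osc_{Q_r(z)}\hat u\le r^\beta$. The box is \emph{good} if every flat solution $u$ satisfies $|\nabla u(z)|\le r^5$, and if for every such $u$ each solution of $\cL_uw=0$ in the box satisfies
\begin{equation}\label{e3.2}
\bigl|w(z)-P_s^{A_r}[w(t-s)1_{B_{r\log r}(x)}](x)\bigr|\le r^{-\alpha}\sup_{Q_r(z)}|w|,\qquad \frac{r^2}8\le s\le\frac{r^2}2.
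\end{equation}
By Lemma \ref{lem2.2}, in a good box \eqref{e3.2} also holds for $w=u^1-u^0-c$. Here $c$ is any constant, and $u^0,u^1$ are any solutions with $\osc\hat u^0+\osc(u^1-u^0)<r^\beta$.

Next let $R=r\log^4r$ and $Z_r(x,t)=\bar B_{3R}(x)\times[t,t+r^2]$. Consider polynomials
\[
\phi(y)=q\cdot(y-x)+\tfrac12M(y-x)\cdot(y-x),\qquad|q|\le r^{-0.92},\quad|M|\le r^{-1.94}.
\]
Suppose that $u$ is a solution in the part of $Z_r(x,t)$ below a time $t'$, with $\hat u\le\phi$ at time $t$ and $\hat u\le\phi+r^{0.09}$ throughout. We call $Z_r(x,t)$ \emph{consistent} if this always implies, for $|y-x|\le d$,
\begin{equation}\label{e3.3}
\hat u(y,t')\le\tfrac12r^{0.09},\qquad\hat u(y,t')\le r^2A_r:M+r^{0.041}\ \text{ if }t'\ge t+r^2-1,
\end{equation}
and if the same holds with $-\hat u$ in place of $\hat u$.

These properties depend only on the noise in the region concerned. Their probabilities are therefore the same on $\mathbb R^d$ and on any torus wide enough to contain that region. They are defined by one quantifier over Polish spaces, and so are universally measurable.

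\begin{theorem}\label{thm3.1}
There is $r_0$ with the following property. For every sufficiently large $r_1$ there is $\epsilon_0>0$ such that, for $\epsilon\le\epsilon_0$ and $|p|\le p_*$, there are matrices $A_r$, equal to $a(p)$ for $r\le r_1$, which satisfy for all scales $r\ge r_0$:
\begin{enumerate}
\item[(H1)] All boxes $Q_r(z)$, $z\in[0,1]^{d+1}$, are good with probability at least $1-e^{-r^\alpha}$.
\item[(H2)] $Z_r(0,0)$ is consistent with probability at least $1-r^{-20d}$.
\item[(H3)] For each $n\in[r^2/2,r^2]$, the planar solution on $\T_n$ obeys $|\hat U|\le r^{\beta/2}$ during time $3r^2$ with probability at least $1-e^{-r^{2\alpha}}$.
\item[(H4)] $|A_r-A_{r/2}|\le r^{-1/60}$.
\end{enumerate}
\end{theorem}

The proof occupies this section. The thresholds in the induction step do not depend on $\epsilon$, so we may choose $r_0$, $r_1$ and $\epsilon_0$ in this order. By (H4), the matrices $A_r$ are uniformly elliptic if $r_1$ is large.

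\smallskip\noindent\emph{The scales $r_0\le r\le r_1$.} As $\epsilon\to0$, the probability that $\|g\|\le r_1^{-10}$ in the regions concerned tends to one. On this event (H3) follows from the maximum principle.

Rescale a flat solution by the factor $r$. Lemma \ref{lem2.1}(b), (c) and interpolation give $|\nabla u-p|+|D^2u|\le Cr^{-0.18}$ in the interior. So $w_t-a(p):D^2w=O(r^{-0.18}\sup|w|)$ there, and Duhamel's formula gives \eqref{e3.2} if $r_0$ is large. This proves (H1).

For (H2), the function
\[
p\cdot y+\phi(y)+s\,a(p):M+g+\frac s{r^2}+2r^{0.09}e^{ds/r^2}\frac{\cosh(|y|/r)}{\cosh(3R/r)}
\]
is a supersolution in $Z_r(0,0)$, and comparison gives \eqref{e3.3}. Finally, (H4) is trivial.

\smallskip
Consistency will be used in the following form. A \emph{net} of $\T_n$ is a set of at most $n^d$ points within distance $d$ of every point.

\begin{lemma}\label{lem3.1}
Let $n\ge7R$. Suppose that for each $x$ in a net of $\T_n$, the cylinder $Z_r(x,t)$ is consistent for some slope $p_x$. Let $\Phi$ have periodic gradient, with
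\[
|\nabla\Phi(x)-p_x|\le r^{-0.92},\qquad|D^2\Phi|\le r^{-1.94},\qquad|D^3\Phi|\le r^{-2.96}.
\]
Then the solution with $u(t)=\Phi$ satisfies $|u-\Phi|\le r^{0.09}$ on $[t,t+r^2]$, and for $|y-x|\le d$,
\[
|u(y,t+r^2)-\Phi(y)-r^2A_r(p_x):D^2\Phi(y)|\le2r^{0.041}.
\]
\end{lemma}

\begin{proof}
On $B_{3R}(x)$, $\Phi$ differs from its second-order Taylor polynomial by at most $\frac12r^{0.041}$. As long as $|u-\Phi|\le r^{0.09}$, the first part of \eqref{e3.3} makes this inequality strict. So it persists, and the second part of \eqref{e3.3} applies.
\end{proof}

\subsection{The linearized flow and its holomorphic extension}\label{sec-3.2}

From now on $L$ is a large scale, and (H1)--(H4) are assumed for $r_0\le r\le L$. We write $X\lesssim Y$ for $X\le(\log L)^CY$, and put $\pi_k=\exp(-\log^kL)$. A quantity is \emph{negligible} if it is $O(L^{-D})$ for every $D$. Let $\ell_0$ be the least scale above $(\log L)^{100d/\alpha}$, and let $P_t=P_t^{A_L}$. We work on $\T_n$ with $L\log^2L\le n\le L^3$, at times $|t|\le20L^2$.

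Let $\Omega_L$ be the event on which $\|g\|\le\log^6L$ in all unit cylinders, and every box of scale $r\in[\ell_0,L]$ is good and contains a solution with $|\hat U|\le r^{\beta/2}$. By (H1) and (H3), $\PP(\Omega_L^c)\le\pi_9$. By (H4), we may use $P_s$ in \eqref{e3.2} at the cost of a constant factor, and we do so. In this subsection we argue deterministically on $\Omega_L$.

\begin{lemma}\label{lem3.2}
Let $\ell_0\le r'\le r\le L$, and let $u$ be a solution in $Q_r(z)$.
\begin{enumerate}
\item[(a)] If $\osc\hat u\le r^\beta/\log^2r$, then $\osc_{Q_{r'}(z)}\hat u\le(r')^\beta/10$.
\item[(b)] If $u$ is flat in all boxes of scale at least $\ell_0$ inside $Q_r(z)$, and $\cL_uw=0$, then $\osc_{Q_{r'}(z)}w\lesssim(r'/r)^{1/2}\osc_{Q_r(z)}w$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $r'\le r/16$. Apply \eqref{e3.2} to $w-w(z)$ at scale $r/4$, at each point of $Q_{r'}(z)$, going back to the common time $t-r^2/32$. The smoothing of the heat kernel gives
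\begin{equation}\label{e3.4}
\osc_{Q_{r'}(z)}w\le C\frac{r'}r\log r\,\osc_{Q_r(z)}w\qquad\text{for }r'\ge r^{1-\alpha}/2.
\end{equation}
Iteration gives (b). For (a), use \eqref{e3.4} with $w=u-U$, where $|\hat U|\le r^{\beta/2}$. This gives the claim for $r'\ge r^{1-\alpha}/2$. It also reproduces the hypothesis at a scale $r'\asymp r^{1-\alpha}$, so we can iterate.
\end{proof}

A \emph{background} on $[t_0,t_1]$ is a solution on $\T_n\times[t_0-2L^2,t_1]$ with $\osc\hat u\le L^\beta/\log^2L$. By Lemma \ref{lem3.2}(a), goodness at scale $\ell_0$, and Lemma \ref{lem2.1}(c), it satisfies on $[t_0,t_1]$
\begin{equation}\label{e3.5}
\osc_{Q_r(z)}\hat u\le r^\beta/10\quad(\ell_0\le r\le L),\qquad\langle u\rangle\le K_0,
\end{equation}
for a fixed $K_0\lesssim1$. A solution is \emph{regular} on $[t_0,t_1]$ if $\langle u\rangle\le2K_0$ there and it is flat in all boxes of scale $r\in[\ell_0,L]$ inside this slab.

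\begin{lemma}\label{lem3.3}
Let $\ell\in[\ell_0,L]$, $t\le16L^2$ and $R_t=(\sqrt t+\ell_1)\log^3L$. Let $w$ be continuous on $\bar B_{R_t}(x)\times[0,t]$ and satisfy \eqref{e3.2} in all boxes of scale in $[\ell,L]$ inside this set. Assume that for times in $[0,2\ell^2]$ one of the following holds:
\begin{itemize}
\item $w=0$, and $\ell_1=0$;
\item $w$ solves an equation of type \eqref{e2.1} with drift bounded by $K$, and $\ell_1=\ell^2(1+K)$.
\end{itemize}
Then $|w(x,t)|\le C\sup|w(\cdot,0)|+C\pi_2\sup|w|$.
\end{lemma}

\begin{proof}
Put $\rho=(\sqrt t+\ell_1)\log L$ and $m(s)=\sup_{s'\le s,\,y}e^{-|y-x|/\rho}|w(y,s')|$. Points within $\rho$ of the lateral boundary contribute at most $C\pi_2\sup|w|$. Comparison with a multiple of $e^{(d/\rho^2+K/\rho)s}\cosh(|y-x|/\rho)$ bounds $m(2\ell^2)$ as required.

At a later time $s$, let $r\le L$ be the largest scale with $r^2\le s/2$, so that $r^2\ge s/16$. Use \eqref{e3.2} with step $r^2/2$. Unless the lateral contribution dominates, this gives
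\[
m(s)\le(1+C\sqrt s/\rho)\,m(31s/32)+Cs^{-\alpha/2}m(s).
\]
The product of the resulting factors along a geometric sequence of times is bounded.
\end{proof}

For periodic $f$, let $\|f\|_*=[f]_{C^\beta}+\|\nabla f\|_{C^{3/2}}$. This is a norm modulo constants, and $P_t$ is a contraction for it.

\begin{lemma}\label{lem3.4}
Let $u$ be regular on $[0,T]$, $T\le16L^2$, and let $G_t$ be the solution operator of $\cL_u$. Then
\begin{equation}\label{e3.6}
\|G_t\psi(\cdot-y)\|_\infty\lesssim(1+t)^{-d/2}.
\end{equation}
Moreover, $w(t)=G_tf$ satisfies
\begin{gather}
|w(z)-w(z')|\lesssim(1+\operatorname{dist}(z,z'))^\beta\|f\|_*,\qquad\langle w\rangle\lesssim\|f\|_*,\label{e3.7}\\
\|G_tf-P_tf\|_*\lesssim t^{-\alpha/4}\|f\|_*\qquad(t\ge1).\label{e3.8}
\end{gather}
\end{lemma}

\begin{proof}
Lemma \ref{lem3.3} applies with $\ell=\ell_0$ and $\ell_1\lesssim1$. Starting from $t_0=t$, put $t_{k+1}=t_k-r_k^2/2$, with $r_k$ chosen as in its proof. Stop at the first $t_J\le\ell_1^2$. Then
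\begin{equation}\label{e3.9}
w(t)=P_{t-t_J}w(t_J)+\sum_{k<J}P_{t-t_k}e_k,\qquad e_k=w(t_k)-P_{t_k-t_{k+1}}w(t_{k+1}).
\end{equation}

For \eqref{e3.6}, let $S=\sup_t(1+t)^{d/2}\|w(t)\|_\infty$. By \eqref{e3.2}, $\|e_k\|_\infty\le Cr_k^{-\alpha}St_k^{-d/2}$. By Lemma \ref{lem3.3}, $e_k$ is negligible outside a ball of radius $C\sqrt{t_k}\log^3L$. The sum in \eqref{e3.9} is therefore at most $C\ell_0^{-\alpha}(\log L)^{3d}St^{-d/2}$, up to negligible terms, and it can be absorbed. The first term is $\lesssim(1+t)^{-d/2}$. Hence $S\lesssim1$.

Now let $\|f\|_*=1$. Lemma \ref{lem3.3}, applied to $w-f(x)$, gives $|w(x,t)-f(x)|\lesssim(1+t)^{\beta/2}$. Lemma \ref{lem3.2}(b) then gives
\[
\osc_{Q_r(x,t)}w\lesssim r^{1/2}t^{(\beta-1/2)/2}\qquad\text{for }\ell_0^2\le r^2\le t/16.
\]
These two bounds and Schauder estimates yield \eqref{e3.7}. They also yield $\|\nabla w(t)\|_{C^{3/2}}\lesssim t^{(\beta-1/2)/2}$ for $t\ge1$.

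By \eqref{e3.2} and \eqref{e3.7}, $\|e_k\|_\infty\lesssim r_k^{\beta-\alpha}$. Thus $e=G_tf-P_tf$ satisfies
\[
|e(x)-e(y)|\lesssim\min\bigl(t^{(\beta-\alpha)/2},\ |x-y|^{1/2}t^{(\beta-1/2)/2}\bigr).
\]
The geometric mean with weights $1-2\beta$ and $2\beta$ is $|x-y|^\beta t^{-0.4\alpha}$. This proves \eqref{e3.8}.
\end{proof}

The next proposition is the central step. Because of the drift, direct perturbation theory over time $L^2$ does not reach perturbations of size $L^\beta$. We reach them by alternating \eqref{e3.8}, on real data, with \eqref{e2.3}.

\begin{proposition}\label{prop3.1}
Let $u$ be a background on $[0,T]$, $T\le16L^2$. There is a deterministic $\sigma\gtrsim1$ such that, for complex $f$ with $\|f\|_*\le\sigma$, the solution with initial value $u(0)+f$ exists on $[0,T]$. Write it as $u(t)+\cW_t(f)$. Then $\cW_t$ is holomorphic, and
\begin{equation}\label{e3.10}
\|\cW_t(f)-f\|_\infty\lesssim L^\beta.
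\end{equation}
For real $f$ the solution is regular, and $\cW(f)$ satisfies \eqref{e3.7}.
\end{proposition}

\begin{proof}
\emph{Step 1: real data.} Consider the data $u(0)+\theta f$, $0\le\theta\le1$. As long as the corresponding solutions are regular, we may integrate \eqref{e3.7} and \eqref{e3.8} in $\theta$. If $\|f\|_*$ is below a suitable negative power of $\log L$, then \eqref{e3.5} and \eqref{e3.7} show that they are regular with strict inequalities. By continuity, they are regular for all $\theta$. Hence there is $T_0\lesssim1$ such that
\begin{equation}\label{e3.11}
\|\cW_t(f)-P_tf\|_*\le t^{-\alpha/5}\|f\|_*\qquad\text{for real }f\text{ and }t\ge T_0/2.
\end{equation}
We may take $T_0\ge\log L$. This step and the next two apply equally from any starting time in $[0,T]$.

\emph{Step 2: short times.} The matrix $a(q)$ is holomorphic for $|\operatorname{Im}q|<1$. Writing $\cW=f+y$, we must solve $\cL_uy=-\cL_uf+\mathcal N(f+y)$ with $y(0)=0$, where $\mathcal N(w)$ is of second order in $(\nabla w,D^2w)$. On $[0,T_0]$, the maximum principle and Schauder estimates bound $\cL_u^{-1}$ by a power of $\log L$. The contraction principle gives a holomorphic solution on a ball of radius $\sigma_0\gtrsim1$, with
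\[
\|\cW_t(f)-G_tf\|_*\lesssim\|f\|_*^2.
\]
We apply \eqref{e3.8} to the real and imaginary parts of $f$ and decrease $\sigma_0$. Then $\|\cW_t(f)\|_*\le2\sigma_0$ for $T_0/2\le t\le T_0$, and Step 1 holds in this ball.

\emph{Step 3: long times.} Put $T_{j+1}=T_j^{1+\alpha/20}$. Suppose that for $t\in[T_j/2,T_j]$ the map $\cW_t$ is holomorphic on the ball of radius $\sigma_j\le\sigma_0$ and bounded there by $2\sigma_j$. Then $\cW_t-P_t$ is bounded by $3\sigma_j$, and by $2T_j^{-\alpha/5}\sigma_j$ at real points. By \eqref{e2.3} there is an absolute constant $c_0>0$ such that
\[
\|\cW_t(f)-P_tf\|_*\le3T_j^{-\alpha/10}\sigma_j\qquad\text{for }\|f\|_*\le c_0\sigma_j.
\]
Put $\sigma_{j+1}=c_0\sigma_j/2$. Any time in $[T_j/2,T_{j+1}]$ is a sum of at most $2T_j^{\alpha/20}$ times in $[T_j/2,T_j]$. Since $P_t$ is a contraction, the corresponding composition starting from $\|f\|_*\le\sigma_{j+1}$ has norm at most
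\[
\sigma_{j+1}+6T_j^{-\alpha/20}\sigma_j\le2\sigma_{j+1}
\]
at every stage. This is the hypothesis for $j+1$. After $O(\log\log L)$ steps we have $T_j\ge T$, and still $\sigma_j\gtrsim1$.

The solution is a concatenation of solutions from Step 2, so $\|\cW_t(f)-f\|_\infty\le L^3$. For real $f$, \eqref{e3.10} follows from \eqref{e3.7}. It extends to complex $f$ by \eqref{e2.3} with $\theta=1/\log L$.
\end{proof}

\subsection{Concentration and consistency}\label{sec-3.3}

Condition on the noise before time $0$, and let $X=u(x,t)$ be a value of a solution, with $t\le16L^2$. Its Malliavin derivative at $(y,s)$ is $\epsilon\,G_{t,s}\psi(\cdot-y)(x)$, where $G_{t,s}$ is the linearized flow from $s$ to $t$. This is nonnegative and has $y$-integral $\epsilon\int\psi$. Hence $\|DX\|_{L^2}\le CL$ always. On $\Omega_L$, if $u$ is regular, \eqref{e3.6} and $d\ge2$ give $\|DX\|_{L^2}\lesssim1$.

We use the Gaussian Poincar\'e inequality $\|X-\E X\|_q\le C\sqrt q\,\bigl\|\|DX\|_{L^2}\bigr\|_q$ \cite{Pi}, with $q=\log^kL$ and $k\le6$. It gives a fixed $K_1\lesssim1$ such that
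\begin{equation}\label{e3.12}
\begin{gathered}
\text{if the bound $\|DX\|_{L^2}\lesssim1$ fails with probability at most }\pi_{k+2},\\
\text{then }\PP(|X-\E X|>K_1)\le\pi_k.
\end{gathered}
\end{equation}

\begin{proposition}\label{prop3.2}
There is $F\lesssim1$ such that the planar solution on $\T_n$ satisfies
\[
\PP\Bigl(\sup_{0\le t\le16L^2}\|\hat U(t)\|_\infty>kF\Bigr)\le2^{-k},\qquad k=1,2,\dots
\]
\end{proposition}

\begin{proof}
Choose a scale $m\lesssim1$ with $m^{\beta/2}\ge K_1+\ell_0$, and choose $n'\in[m^2/2,m^2]$ with $n/n'$ an integer. Use a noise which is $n'$-periodic for $t<0$, and independent and $n$-periodic for $t>0$. Boxes of scale at most $m$, and boxes inside $\{t\ge0\}$, see noise with the correct law. We define $\Omega_L$ using only these boxes, which are the only ones needed below.

Let $u$ be the planar solution started at time $-2m^2$. By (H3) and Markov's inequality, for a set of pasts of probability at least $0.9$ we have $|\hat u|\le m^{\beta/2}$ on $[-2m^2,0]$ and $\PP(\Omega_L^c\mid\text{past})\le\pi_8$. Fix such a past, and put
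\[
\rho=\frac{m^\beta}{2\log^2m},\qquad Y_T=\min\Bigl(\rho,\sup_{0\le t\le T}\|\hat u(t)\|_\infty\Bigr).
\]
On $\Omega_L\cap\{Y_T<\rho\}$, the solution $u$ is regular on $[0,T]$. Indeed, Lemma \ref{lem3.2}(a) handles the scales below $m$, and flatness at larger scales is immediate. Almost everywhere, $DY_T$ is zero on $\{Y_T=\rho\}$ and is otherwise, up to sign, the derivative of a value of $u$. So \eqref{e3.12} applies to $Y_T$.

Suppose that $\E Y_T\le\rho/2$. Then $\PP(Y_T=\rho)\le\pi_6$. Hence \eqref{e3.12} applies with $k=3$ to each $\hat u(x,t)$, $t\le T$. By comparison and \eqref{e3.1}, the mean of $\hat u(x,t)$ is at most $m^{\beta/2}$ in absolute value. A union bound over a grid, and flatness at scale $\ell_0$, give $Y_T\le3m^{\beta/2}$ outside an event of negligible probability. Thus $\E Y_T\le4m^{\beta/2}<\rho/2$.

Since $\E Y_T$ is continuous in $T$, the conclusion holds for $T=16L^2$. By comparison, the planar solution started at time $0$ is bounded by $F=4m^{\beta/2}$ with probability at least $1/2$. For general $k$, restart at the hitting times of $F,2F,\dots$ and use comparison and the strong Markov property.
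\end{proof}

In particular, $|\hat U|\le F_1:=F\log^{10}L$ outside an event of probability $\pi_9$.

\begin{proposition}\label{prop3.3}
There is a matrix $A_r$ for which {\rm(H2)--(H4)} hold at $r=2L$.
\end{proposition}

\begin{proof}
(H3) follows from Proposition \ref{prop3.2}. For (H2), take $n=L^2$ and let $U$ be the planar solution started at $-2L^2$. We work on $\Omega_L\cap\{|\hat U|\le F_1\}$, where $U$ is a background on $[0,r^2]$.

Let $\zeta$ be an even cutoff equal to $1$ on $B_{4R}$ and supported in $B_{5R}$. Let $\Theta$ increase smoothly from $0$ on $B_R$ to $2r^{0.09}$ outside $B_{2R}$. Put $f_1=\zeta\,q\cdot y$ and $f_2=\frac12\zeta\,My\cdot y$. Then
\[
\|f_1\|_*\lesssim r^{-0.02},\qquad\|f_2\|_*\lesssim r^{-0.04},\qquad\|\Theta\|_*\lesssim r^{-0.01},
\]
so Proposition \ref{prop3.1} applies to their sums.

Let $X(f)=\hat U(0,r^2)+\cW_{r^2}(f)(0)$. Let $\bar X(f)$ be the mean of $u(0,r^2)$ for the solution with the deterministic initial value $p\cdot y+f$. By \eqref{e3.12} and comparison, $|X(f)-\bar X(f)|\lesssim1$ outside an event of negligible probability. This holds for all $q$ and $M$ at once, by a union bound over a fine grid and comparison. Since $f_1$ is odd, $\bar X(f_1)=0$.

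Define $A_r$ by
\begin{equation}\label{e3.13}
r^2A_r:M=\bar X(f_2)
\end{equation}
as $M$ runs through $r^{-1.94}$ times a fixed orthonormal basis of the symmetric matrices. By \eqref{e3.10} and Cauchy's estimates, $\|D^2X\|\lesssim r^{0.1}$. Hence $|DX(0)f_2-r^2A_r:M|\lesssim r^{0.02}$, first on the basis and then, by linearity, for all admissible $M$. Moreover,
\[
|X(f_1+f_2)-X(f_1)-DX(0)f_2|\lesssim r^{0.1}r^{-0.02}r^{-0.04}.
\]
Therefore $|X(f_1+f_2)-r^2A_r:M|\lesssim r^{0.04}$.

Now put $V=U+\cW(f_1+f_2+\Theta)+F_1$. We apply Lemma \ref{lem3.3} to the linearized flows and integrate along segments of real data. This shows that $\hat V\ge\phi+r^{0.09}$ on $|y|=3R$ and that $|\hat V(0,\cdot)|\lesssim r^{0.08}$. It also shows that $\Theta$ has a negligible effect at $y=0$. Also $\hat V\ge\phi$ on $B_{3R}$ at time $0$. Thus $V$ lies above every solution $u$ in the definition of consistency. Since $V$ is regular, \eqref{e3.3} follows. The lower bounds are symmetric. This proves (H2).

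For (H4), take $n=r^{1.02}$ and $\Phi=p\cdot x+cr^{0.1}\cos(k\cdot x)$. Here $c$ is small and $k=2\pi j/n$, with $j=e_i$ or $j=e_i+e_{i'}$. With positive probability, Lemma \ref{lem3.1} applies both to one step at scale $r$ and to four steps at scale $r/2$. Both describe the same solution, so
\[
r^{0.1}r^2\,|(A_r-A_{r/2})k\cdot k|\le Cr^{0.041}.
\]
Hence $|A_r-A_{r/2}|\le Cr^{-0.019}\le r^{-1/60}$.
\end{proof}

\subsection{Closing the induction}\label{sec-3.4}

We first improve the exponent in \eqref{e3.2} from $\alpha$ to $\kappa$, at the price of a weaker probability bound. Let
\[
\cQ(z)=\bar B_{L\log^5L}(x)\times[t-5L^2,t],\qquad\rho_*=L^\beta/\log^3L.
\]
Call $\cQ(z)$ \emph{very good} if every solution $u$ in it with $\osc\hat u\le\rho_*$ has two properties. First, $|\nabla u(z)|\le L$. Second, every solution of $\cL_uw=0$ in $\cQ(z)$ satisfies \eqref{e3.2} for $r=L$, with right side $L^{-\kappa}\sup_{\cQ(z)}|w|$.

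\begin{proposition}\label{prop3.4}
All $\cQ(z)$, $z\in[0,1]^{d+1}$, are very good with probability at least $1-L^{-10d}$.
\end{proposition}

\begin{proof}
Take $n=L^2$ and a scale $\ell\asymp L^{1/1.03}$. We work on the event where $\Omega_L$ holds, the planar solution started at $-6L^2$ obeys $|\hat U|\le F_1$, and all $Z_\ell(y,t')$ are consistent, for $y$ in a net and $t'\in\ell^2\mathbb Z$, $|t'|\le L^2$. By (H2), this event has the required probability. The gradient bound follows from Lemma \ref{lem3.2}(a) and goodness at scale $\ell_0$. Normalize $|\hat u|\le\rho_*$ and $\sup|w|=1$.

\emph{Step 1: transfer to the torus.} Let $\tilde u$ be the solution on $\T_n$ with value $p\cdot y+\zeta\hat u$ at time $t-4L^2$, where the cutoff $\zeta$ equals $1$ on the half ball of $\cQ(z)$. By comparison with $U$, it is a background on $[t-2L^2,t]$. On the half ball, extend it by $u$ to earlier times. Lemma \ref{lem3.3} with the scale $L/2$ shows that $\tilde u-u$ is negligible on the quarter ball. By interpolation, so are its first two derivatives there during $[t-L^2,t]$.

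Let $\zeta'$ be a cutoff supported in the quarter ball and equal to $1$ on half of it, and put $f=\zeta'w(t-s)$. By Lemma \ref{lem3.2}(b) and Schauder estimates, $\|f\|_*\lesssim L^{-\beta}$. The function $\cL_{\tilde u}(\zeta'w)$ is negligible where $\zeta'=1$ and is $\lesssim1$ elsewhere. Let $\cW_s$ be the map of Proposition \ref{prop3.1} for $\tilde u$, started at time $t-s$. By Duhamel's formula and Lemma \ref{lem3.3}, $w(z)$ differs negligibly from $[D\cW_s(0)f](x)$. It is therefore enough to prove
\begin{equation}\label{e3.14}
|DE(0)f|\le\tfrac12L^{-\kappa},\qquad\text{where }E(h):=[\cW_s(h)-P_sh](x).
\end{equation}

\emph{Step 2: real perturbations.} Let $\|h\|_*\le\sigma$ be real and let $v=\tilde u+\cW(h)$. By \eqref{e3.5} and \eqref{e3.7}, $|\hat v(z')-\hat v(z'')|\lesssim(1+\operatorname{dist}(z',z''))^\beta$. Let $\phi$ be the mollification of $\hat v(t-s)$ at length $\ell^{1.025}$. Then
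\[
\|\phi-\hat v(t-s)\|_\infty\lesssim\ell^{0.1025},\qquad|D^k\phi|\lesssim\ell^{1.025(0.1-k)}\quad(1\le k\le4).
\]
So Lemma \ref{lem3.1} applies at scale $\ell$ to $p\cdot y+P_{t'}\phi$ for every $t'\ge0$. Each step agrees with $P_{\ell^2}$ up to $3\ell^{0.041}$, because by (H4) replacing $A_\ell$ with $A_L$ costs $\lesssim\ell^{0.036}$. There are $O(\ell^{0.06})$ steps, and the errors add by comparison. The two incomplete steps at the ends cost $\lesssim\ell^{0.1}$. Hence
\[
\|\hat v(t)-P_s\hat v(t-s)\|_\infty\lesssim\ell^{0.1025}\le L^{\beta-1.2\kappa}.
\]
Subtracting the case $h=0$ gives $|E(h)|\lesssim L^{\beta-1.2\kappa}$.

\emph{Step 3: infinitesimal perturbations.} By Proposition \ref{prop3.1}, $E$ is holomorphic and $|E|\lesssim L^\beta$. By \eqref{e2.3} with $\theta=1/\log L$, the bound of Step 2 holds on the complex ball of radius $\sigma/\log L$. Cauchy's estimate gives $|DE(0)f|\lesssim L^{\beta-1.2\kappa}\|f\|_*\lesssim L^{-1.2\kappa}$. This proves \eqref{e3.14}.
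\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3.1}]
Let $r>r_1$, and assume (H1)--(H4) at all smaller scales. Proposition \ref{prop3.3} gives (H2)--(H4) at scale $r$. To prove (H1), let $L$ now be the largest scale with $L^{1+\kappa/4}\le r$. Put
\[
\lambda=r/L\asymp L^{\kappa/4},\qquad J=\lceil r^\alpha\rceil\le\lambda^{1/500}.
\]

Call a point $z'$ \emph{bad} if $\cQ(z')$ is not very good. Regions at distance $L\log^6L$ from each other are independent in this respect. By Proposition \ref{prop3.4}, outside an event of probability $(r^{d+3}L^{-10d})^J\le e^{-2J}$, the bad points of $\bigcup_{z\in[0,1]^{d+1}}Q_r(z)$ are covered by $J$ balls of radius $2L\log^6L$. We may also assume that this region contains a solution with $|\hat U|\le r^{\beta/2}$, and that $\|g\|\le r^2$ in it. The total excluded probability is at most $e^{-r^\alpha}$.

\emph{Step 1: crossing the bad set.} Let $\lambda^{1/2}/2\le k\le\lambda$ be a power of $2$. Suppose that $u$ is a solution in $Q_{kL}(z)$ with
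\begin{equation}\label{e3.15}
\osc_{\cQ(z')}\hat u\le\rho_*\qquad\text{for all }z'\in\bar B_{\frac12kL\log(kL)}(x)\times[t-\tfrac12k^2L^2,t].
\end{equation}
Let $\cL_uw=0$ and $|w|\le1$. For $s\in[\frac18k^2L^2,\frac12k^2L^2]$, let $h$ be the evolution under $P$ of $w(t-s)1_{B_{kL\log(kL)}(x)}$, started at time $t-s$. We claim that
\begin{equation}\label{e3.16}
|w-h(z)|\le k^{-1/3}\qquad\text{on }\cQ(z).
\end{equation}

Let $z'$ be within $k^{2/3}L$ of $z$, not later than $z$, and at distance at least $k^{1/2}L$ from the $J$ balls. Telescope from $z'$ down to time $t-s$ as in \eqref{e3.9}, in at most $4k^2$ steps of length in $[L^2/8,L^2/2]$. The defects are at most $2L^{-\kappa}$ at points of the set in \eqref{e3.15} which are not bad, and at most $2$ elsewhere. The complement of that set has negligible Gaussian weight. Each ball meets $\lesssim1$ of the time levels and has weight $\lesssim k^{-d/2}$. Hence
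\[
|w(z')-h(z')|\lesssim k^2L^{-\kappa}+Jk^{-1}.
\]

Now consider the cylinders with vertex $z$ and parabolic radii $4jk^{1/2}L$, $1\le j\le10J$. By counting, one of them has its parabolic boundary at distance at least $k^{1/2}L$ from all the balls. On this cylinder $\osc h\le CJk^{-1/2}$. The maximum principle for $w$ gives \eqref{e3.16}.

\emph{Step 2: every flat solution satisfies \eqref{e3.15}.} Let $u$ be flat in $Q_r(z)$. After subtracting a constant, Lemma \ref{lem2.2} joins $U$ to $u$ by solutions $u^\theta$ with $|\p_\theta u^\theta|\le r^\beta$. Take $k\asymp\lambda^{1/2}$ and $K=\lceil4r^\beta/\rho_*\rceil\lesssim\lambda^{1/10}$. Let $D_j$ be the set of points of $Q_r(z)$ at distance at least $jkL\log^2L$ from its parabolic boundary. We show by induction on $j\le K+1$ that
\[
\osc_{\cQ(z')}\hat u^\theta\le\rho_*/2\qquad\text{for }z'\in D_j,\quad\theta\le(j-1)/K.
\]

The case $j=1$ is clear. The case $j$ implies the bound $\rho_*$ on $D_j$ for all $\theta\le j/K$. Thus Step 1 applies to $\p_\theta u^\theta$ at every $z'\in D_{j+1}$. Integrating in $\theta$ gives
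\[
\osc_{\cQ(z')}\hat u^\theta\le2r^{\beta/2}+2k^{-1/3}r^\beta\le\rho_*/2,
\]
since $k^{-1/3}r^\beta\asymp\lambda^{-1/15}L^\beta$. As $KkL\log^2L\lesssim\lambda^{0.6}L$ is much smaller than $r$, the solution $u$ satisfies \eqref{e3.15} with $k=\lambda$.

\emph{Step 3: conclusion.} Step 1 with $k=\lambda$, together with (H4), gives \eqref{e3.2} with the factor $\lambda^{-1/3}+CL^{-1/60}\le r^{-\alpha}$. On the parabolic boundary of the cylinder found in Step 1 we have $|\nabla u|\le L$. Lemma \ref{lem2.1}(a) then gives $|\nabla u(z)|\le L+Cr^4\le r^5$. So $Q_r(z)$ is good.
\end{proof}

\section{Homogenization and fluctuations}\label{sec-4}

In this section $p_*>0$ is arbitrary and $\epsilon\le\epsilon_0(d,\psi,p_*)$, as given by Theorem \ref{thm3.1}. All results of Section \ref{sec-3} now hold for every large $L$.

\subsection{The effective equation}\label{sec-4.1}

\begin{theorem}\label{thm4.1}
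Let $d\ge2$. The limit $\bar a(p)=\lim_{r\to\infty}A_r(p)$ exists for $|p|\le p_*$. It is positive definite and H\"older continuous in $p$, and it tends to $a(p)$ uniformly as $\epsilon\to0$. For large $N$, the solution of \eqref{e1.1} on $\T_N$ with $u(0)=p\cdot x$ satisfies
\[
\PP\Bigl(\sup_{x,\ t\le N^2}|u(x,t)-p\cdot x|>k(\log N)^C\Bigr)\le2^{-k},\qquad k=1,2,\dots
\]
\end{theorem}

\begin{proof}
By (H4), $|\bar a-A_r|\le Cr^{-1/60}$ and $|\bar a-a|\le Cr_1^{-1/60}$. By \eqref{e3.13}, $\bar a$ does not depend on $r_1$, which can be taken arbitrarily large as $\epsilon\to0$. If $|p-p'|\le1/r$, apply Lemma \ref{lem3.1} with both slopes to the functions $\Phi$ in the proof of Proposition \ref{prop3.3}. This gives $|A_r(p)-A_r(p')|\le Cr^{-0.019}$, and hence H\"older continuity.

For the last claim, use Proposition \ref{prop3.2} with $L\asymp N/\log^2N$. Comparison on $O(\log^4N)$ successive time intervals gives the case $k=1$. The strong Markov property gives the other cases as before.
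\end{proof}

Extend $\bar a$ to a bounded, continuous, positive definite function on $\mathbb R^d$. For Lipschitz $u_0$ with periodic gradient, the problem
\begin{equation}\label{e4.1}
\bar u_t=\bar a(\nabla\bar u):D^2\bar u,\qquad\bar u(0)=u_0,
\end{equation}
has a unique viscosity solution with periodic gradient, and it preserves the Lipschitz bound \cite{CIL}.

\begin{theorem}\label{thm4.2}
Let $d\ge2$, and let $u_0$ have $1$-periodic gradient with $\|\nabla u_0\|_\infty<p_*$. Let $u^N$ solve \eqref{e1.2} with $u^N(0)=u_0$. Then for every $T>0$,
\[
\sup_{x,\ t\le T}|u^N(x,t)-\bar u(x,t)|\longrightarrow0\qquad\text{in probability as }N\to\infty.
\]
\end{theorem}

\begin{proof}
It suffices to consider a sequence $N_j\ge j$, realized on one probability space. Choose a scale $r\asymp N^{1/1.95}$. By (H2) and the Borel--Cantelli lemma, almost surely the following holds for large $j$. All $Z_r(x,t)$ are consistent, for $x$ in a net of $\T_N$, integers $0\le t\le(T+1)N^2$, and all slopes in a $1/r$-dense grid.

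Let $\varphi$ be smooth with $1$-periodic gradient and $|\nabla\varphi|<p_*$. Lemma \ref{lem3.1} applies to $N\varphi(\cdot/N)$, and $r^{0.041}\ll r^2/N\asymp r^{0.05}$. By comparison, the solution of \eqref{e1.2} starting from $\varphi$ stays within $C_\varphi t+o(1)$ of $\varphi$. Approximating $u_0$ by such $\varphi$, we see that the upper and lower relaxed limits $u^*,u_*$ of $u^N$ are finite and equal $u_0$ at $t=0$.

Suppose now that $\varphi(x,t)$ is smooth and $u^*-\varphi$ has a strict local maximum at a point with $t>0$ and $|\nabla\varphi|<p_*$. Along a subsequence, $\Phi=N\varphi(\cdot/N,\cdot/N^2)+\text{const}$ touches the unscaled solution from above at points $(y,t')$ whose rescalings converge to that point. Choose a net point $x$ within $d$ of $y$, and an integer $t$ with $t+r^2-1\le t'\le t+r^2$. Choose a grid slope $p$ within $1/r$ of $\nabla\Phi(x,t)$. In time $r^2$ the function $\Phi$ changes by $O(r^{0.05})$. So \eqref{e3.3} applies and gives
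\[
\Phi(y,t')-\Phi(y,t)\le r^2A_r(p):D^2\Phi(x,t)+2r^{0.041}.
\]
Dividing by $r^2/N$ and passing to the limit yields $\varphi_t\le\bar a(\nabla\varphi):D^2\varphi$. In the same way, $u_*$ is a supersolution for such test functions.

Finally, compare $u^*$ and $u_*$ with $\bar u$ by doubling variables \cite[Section 8]{CIL}. The gradients which occur lie in semijets of $\bar u$, so they are smaller than $p_*$. Hence $u^*\le\bar u\le u_*$, which is uniform convergence.
\end{proof}

\subsection{Fluctuations of surfaces}\label{sec-4.2}

\begin{theorem}\label{thm4.3}
Let $d=2$ and $|p|\le p_*$. Let $u$ solve \eqref{e1.1} on $\T_N$ with $u(0)=p\cdot x$, and put $h^N(x,t)=u(Nx,N^2t)-Np\cdot x$. There is a constant $\bar\sigma(p)\ge\epsilon\int\psi$ with the following property. For any finitely many times $t_i$ and $\varphi_i\in C^\infty(\T_1)$, the vector $(\int h^N(\cdot,t_i)\varphi_i)_i$ converges in law to the corresponding vector for the solution of
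\[
dh=\bar a(p):D^2h\,dt+\bar\sigma(p)\,d\mathcal B\quad\text{on }\T_1,\qquad h(0)=0.
\]
\end{theorem}

\begin{proof}
Take a scale $L\asymp N^{1-\alpha/10}$, and put $\lambda=N/L$ and $\tau=L^2$. Let $U_j$ be the planar solution started at time $j\tau$, and let $D_j=(U_j-U_{j+1})((j+2)\tau)$. By Theorem \ref{thm4.1}, all $\hat U_j$ are $\lesssim1$ outside an event of negligible probability, and their moments of any fixed order are $\lesssim1$. So \eqref{e3.2} applies to each $U_j-U_{j+1}$ at scale $L$.

Fix $t>0$ and put $J=\lfloor t\lambda^2\rfloor-2$. We use \eqref{e3.2} at most $C\lambda^2$ times for each $j$. Since $\lambda^4L^{-\alpha}\ll N^{-\alpha/2}$, we obtain in $L^2(\PP)$
\begin{equation}\label{e4.2}
\hat U_0(N^2t)=\sum_{j<J}P_{N^2t-(j+2)\tau}D_j+\hat U_J(N^2t)+O(N^{-\alpha/2}).
\end{equation}

Next we localize. For $s\le(j+3)\tau$, compare $U_j(x,s)$ with the planar solution on a torus of side $L\log^5L$, driven by the white noise in the square of that side centered at $x$. Their difference satisfies \eqref{e3.2} at all scales above some $\ell\lesssim1$. For the first $2\ell^2$ units of time its drift is $\lesssim1$. This follows from Lemma \ref{lem2.1}(a), (c), after extending both solutions backward as planes with $g=0$. By Lemma \ref{lem3.3}, the difference is negligible at $x$.

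We may thus replace $D_j$ and $\hat U_J$ by these local versions, which are centered by \eqref{e3.1}. The new field $D_j(x)$ is stationary. It has range of dependence $\lesssim L$ in $x$ and is $1$-dependent in $j$. Its covariance near the diagonal does not depend on $N$.

Test \eqref{e4.2} against $N^{-2}\varphi(\cdot/N)$. The term $\hat U_J$ has variance $\lesssim\lambda^{-2}$. The $j$th term $Y_j$ satisfies $\E Y_j^4\lesssim\lambda^{-4}$. The test functions vary on the length $N$, so for some $c>0$,
\[
\operatorname{Var}\Bigl(\sum_jY_j\Bigr)=\sigma_L^2\int_0^t\|P_s^{\bar a(p)}\varphi\|_{L^2(\T_1)}^2\,ds+O(N^{-c}),
\]
where
\[
\sigma_L^2=L^{-2}\sum_{|k|\le1}\int\E[D_0(0)D_k(x)]\,dx.
\]
The analogous formula holds for covariances. Take $\varphi=1$ and use both $L$ and $2L$ for the same $N$. This gives $|\sigma_L^2-\sigma_{2L}^2|\le CL^{-c}$, so $\sigma_L^2$ converges to a limit $\bar\sigma^2$.

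Deleting every $\lceil\lambda^{1/2}\rceil$th term changes the sum by a variable of variance $\lesssim\lambda^{-1/2}$. What remains is a sum of independent blocks whose fourth moments add up to $\lesssim\lambda^{-1/2}$. Lyapunov's theorem and the Cram\'er--Wold device give the convergence in law.

Finally, let $\xi$ be $N^{-2}$ times the total white noise in $\T_N\times[0,N^2]$, which is a standard Gaussian variable. Shifting $\xi$ by $\mu$ adds $\epsilon\mu\int\psi$ to $h^N(\cdot,1)$. Gaussian integration by parts gives $\E[\xi\int h^N(\cdot,1)]=\epsilon\int\psi$. Hence $\bar\sigma\ge\epsilon\int\psi$.
\end{proof}

\begin{remark}
(a) The bound $\epsilon_0$ depends on the range of slopes, and large noise is not treated. Neither is the normal noise $\sqrt{1+|\nabla u|^2}\circ dW$ of \cite{FLP}. Additivity is used, in particular, in Lemma \ref{lem2.1}(a), which keeps gradients polynomially bounded in bad regions.

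(b) For radial $\psi$, a formal expansion gives $\bar a(0)=(1-\epsilon^2/(2d)+\cdots)I$. This suggests that \eqref{e4.1} differs from the MCF for $\epsilon>0$. We do not prove the expansion.
\end{remark}

\end{document}
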